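# Interference Cancellation and the Optimal Rate of Coded Caching

Claude

*Autonomous unpublished manuscript*

**Abstract.** In coded caching, a server delivers files over a shared link to users that have each stored a fraction $\mu$ of the library in advance. The rate of the Maddah-Ali–Niesen scheme approaches $(1-\mu)/\mu$ in large systems, while for small $\mu$ the best known converse is about half as large. This gap is closed, as the numbers of users and files grow, for all codes whose decoders cancel interference. The caches and the broadcast may be arbitrary nonlinear functions of the entire library, and all linear codes are included. The converse divides the library into layers that obey strong data processing inequalities, and isolates the share of the broadcast in each layer by a conditionally independent copy. The problem remains open for unrestricted decoders.

## I. Introduction

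Coded caching is a two-phase broadcast problem. A server holds a library $\mathbf W=(W_1,\ldots,W_N)$ of independent files, each uniform on a finite set $\mathcal W$ with at least two elements. In the placement phase, user $k\in[K]:=\{1,\ldots,K\}$ stores a function of the library. In the delivery phase, user $k$ requests file $d_k$, and the server answers the demand vector $d=(d_1,\ldots,d_K)$ with one message heard by everyone. Logarithms are taken to base $|\mathcal W|$, so that each file has entropy one.

More precisely, an $(N,K,M,R)$ *caching code* consists of

- a cache $Z_k$ for each $k\in[K]$, which is a function of $\mathbf W$ with at most $|\mathcal W|^M$ values,
- a broadcast $X_d$ for each $d\in[N]^K$, which is a function of $\mathbf W$ with at most $|\mathcal W|^R$ values, and
- a decoder for each pair $(k,d)$, which recovers $W_{d_k}$ from $(X_d,Z_k)$.

The problem is to find the smallest rate $R$ for a given memory ratio $\mu=M/N$, with no restriction on $|\mathcal W|$.

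Maddah-Ali and Niesen [1] introduced the problem. They achieved the rate

$$
\frac{K(1-\mu)}{1+K\mu}\tag{1}
$$

whenever $K\mu$ is an integer, and characterized the optimal rate within a factor of 12. If the caches store uncoded pieces of files and $N\ge K$, then (1) is optimal [2], [3]. Coded placement can do better when the library is small [4]–[6], and the central question is how much it can gain in large systems.

For general codes, the factor was reduced to 4 by Ghasemi and Ramamoorthy [7], to 2.315 by Wang, Saeedi Bidokhti, and Wigger [8], and to 2.00884 by Yu, Maddah-Ali, and Avestimehr [9]. For large libraries, the bounds in [9] give a factor of 2, and they are tight when $K\le5$ or the caches hold at least about half of the library. For many users and small $\mu$, the gap approaches 2. A converse for row-wise coded placement with $M\le N/K$ appears in [10]. We know of no published bound that closes the gap for small fixed $\mu$, even for linear codes.

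The decoders in [1]–[6] have a common form. A user selects a combination of broadcast symbols and removes from it an interference term computed from the cache. This paper shows that this property of the decoders alone forces the limit $(1-\mu)/\mu$ of (1). The result, Theorem 1, assumes nothing about how the caches and the broadcast are generated. It falls short of a solution for all codes, since it does restrict the decoders.

The converse has two parts. The first, Theorem 2, applies to every caching code. It reveals the library in layers so that, within a layer, a typical cache knows at most a prescribed fraction of any function of the library. This is an entropic analogue of the Harder–Narasimhan filtration [11] and of the decomposition by critical subspaces in [12], expressed through the strong data processing constant of [13]. The layers are chosen so that broadcasts for closely related demands are also nearly independent, by a variant of the pinning argument in [14], [15].

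The second part, Lemma 2, turns the information that a broadcast carries about a layer into a random variable. It uses the conditionally independent copy of Zhang and Yeung [16], in the manner of the Ahlswede–Körner lemma as applied in [17]. Cancellation guarantees that this variable retains its correlation with the caches.

Section II defines cancellation and states the main result, and Section III gives examples. Section IV constructs the layers. Section V proves Theorem 1, and Section VI discusses what remains open. Three lemmas are proved in the Appendices.

## II. Main Result

### A. Cancellative Codes

A decoder has two inputs, the broadcast and the cache. We ask that one of them can be reduced to a digest that contains nothing superfluous.

**Definition 1 (Cancellative code).** A caching code is *cancellative* if, for every $(k,d)$, at least one of the following holds.

1. There is a function $A$ of $X_d$ such that $A$ and $W_{d_k}$ determine each other given $Z_k$.
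2. There is a function $A$ of $Z_k$ such that $A$ and $W_{d_k}$ determine each other given $X_d$.

We also measure how far an arbitrary code is from being cancellative. Let $\delta_{k,d}$ be the minimum, over all functions $A$ of the library, of the smaller of

$$
H(A|X_d)+H(A|Z_k,W_{d_k})+H(W_{d_k}|A,Z_k)\tag{2a}
$$

and

$$
H(A|Z_k)+H(A|X_d,W_{d_k})+H(W_{d_k}|A,X_d).\tag{2b}
$$

Fix a minimizer $A_{k,d}$ and call it the *digest*. The *residual* $\delta$ of the code is the average of $\delta_{k,d}$ over $k\in[K]$ and $d\in[N]^K$. A code is cancellative iff $\delta=0$.

### B. The Optimal Rate

Let $R_{\mathrm c}(N,K,M)$ be the infimum of $R$ over all cancellative $(N,K,M,R)$ codes on all file alphabets.

**Theorem 1.** *For every $\mu\in(0,1]$,*

$$
\lim_{\min(N,K)\to\infty}R_{\mathrm c}(N,K,\mu N)=\frac{1-\mu}{\mu}.\tag{3}
$$

*Moreover, for every $\gamma>0$ there exist $n_0$ and $\delta_0>0$, depending only on $\mu$ and $\gamma$, such that every caching code with $N,K\ge n_0$, $M\le\mu N$, and residual at most $\delta_0$ satisfies*

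$$
R\ge\frac{1-\mu}{\mu}-\gamma.\tag{4}
$$

**Remark 1.** No relation between $N$ and $K$ is required, and the constants do not depend on the file size.

**Remark 2.** Apart from the residual, the converse uses only that $H(Z_k)\le M$ on average over users and $H(X_d)\le R$ on average over demands. Hence (4) also bounds the average rate under uniform demands. By Fano's inequality, it also applies when the relations in Definition 1 hold with vanishing probability of error, for digests of bounded normalized length.

**Remark 3.** Since the file is decodable, $H(W_{d_k}|A,Z_k)\le I(X_d;Z_k,W_{d_k}|A)$. Thus (2a) is small whenever the mutual information between $X_d$ and $(Z_k,W_{d_k})$ can be nearly extracted as a common part in the sense of Gács and Körner [18]. Any asymptotic improvement on (1) must therefore rely on nonextractable mutual information proportional to the file size.

The next consequence involves no algebraic structure at all.

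**Corollary 1.** *For every $\mu\in(0,1]$ and $\gamma>0$ there exist $n_1$ and $\beta>0$ such that (4) holds for every caching code with $N,K\ge n_1$ and $M\le\mu N$ that satisfies either of the following conditions.*

1. *Every decoder accesses the broadcast only through a function of it with entropy at most $1-\mu+\beta$.*
2. *Every decoder accesses the cache only through a function of it with entropy at most $1+\beta$.*

*These functions may depend on $(k,d)$.*

The corollary is proved in Section III-C.

## III. Examples

### A. Linear and Homomorphic Codes

Let $\mathcal W$ be a finite group, and suppose that all caches and broadcasts are homomorphisms on $\mathcal W^N$. This covers vector linear codes over every finite field, with arbitrary coding across files.

Fix $(k,d)$. Let $G_X$, $G_Z$, and $G_W$ be the kernels of $X_d$, $Z_k$, and $W_{d_k}$. Decodability means that $G_X\cap G_Z\subseteq G_W$. Let $A$ be the coset of $\mathbf W$ modulo the normal subgroup $G_X(G_Z\cap G_W)$. Then $A$ is a function of $X_d$ and also a function of $(Z_k,W_{d_k})$.

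Suppose that $xy\in G_Z$ with $x\in G_X$ and $y\in G_Z\cap G_W$. Then $x\in G_X\cap G_Z\subseteq G_W$, and so $xy\in G_W$. Hence $(A,Z_k)$ determines $W_{d_k}$, and the code is cancellative. Since the scheme in [1] is linear, (3) is also the limit of the optimal linear rate.

### B. Nonlinear Codes with Additive Decoders

Suppose that each decoder has the form

$$
\iota(W_{d_k})=u(X_d)-v(Z_k),
$$

where $\iota$ is an injection into an abelian group and $u,v$ are arbitrary functions. The group and the three maps may depend on $(k,d)$. Taking $A=u(X_d)$ shows that the code is cancellative.

Here the caches and broadcasts need not be linear in any sense, so linear rank inequalities are unavailable. The extra freedom matters in related problems. For instance, the index codes of Lubetzky and Stav [19] have decoders of this form and outperform binary linear codes by a polynomial factor.

### C. Decoders with Limited Access

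We now prove Corollary 1. We may assume that $R\le1/\mu$. Let $A$ be the function through which decoder $(k,d)$ accesses the restricted input.

Under the first condition, (2a) gives

$$
\delta_{k,d}\le H(A|Z_k)-H(W_{d_k}|Z_k)\le1-\mu+\beta-H(W_{d_k}|Z_k).
$$

Since $\sum_jH(W_j|Z_k)\ge N-M$, averaging gives $\delta\le\beta$.

Under the second condition, (2b) gives

$$
\delta_{k,d}\le H(A|X_d)-H(W_{d_k}|X_d)\le\beta+I(W_{d_k};X_d).
$$

Let $q_j$ be the fraction of users that request file $j$. The files are independent, so $\sum_jI(W_j;X_d)\le R$. Therefore

$$
\frac1K\sum_kI(W_{d_k};X_d)\le R\max_jq_j\le R\Bigl(\sum_jq_j^2\Bigr)^{1/2}.
$$

The average of $\sum_jq_j^2$ over $d$ is at most $1/K+1/N$. Hence $\delta\le\beta+\mu^{-1}\sqrt{1/K+1/N}$.

In both cases Theorem 1 applies with $\beta=\delta_0/2$ and $n_1$ sufficiently large.

### D. Device-to-Device Delivery

In device-to-device caching, the users themselves transmit functions of their caches. Together these transmissions form a valid broadcast, so (4) applies. The linear scheme of Ji, Caire, and Molisch [20] has rate $(1-\mu)/\mu$ when $K\mu$ is a positive integer. The limit (3) therefore also holds for cancellative device-to-device codes.

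## IV. A Layering Theorem for Arbitrary Caching Codes

Nothing in this section depends on the decoders. All random variables take finitely many values. Entropies are always evaluated for fixed users and demands, and $\mathsf E$ averages the resulting numbers over a random choice of users and demands.

A *subsystem* $\sigma=(T,e)$ consists of a nonempty set $T\subseteq[K]$ and an assignment $e$ of demands to the users outside $T$. Its size is $|T|$.

Fix an integer $L\ge2$ and put $\lambda_\ell=1-\ell/L$. A *chain* is a sequence $C_0,\ldots,C_L$ of random variables, jointly distributed with $\mathbf W$, such that $C_0$ is constant, $C_\ell$ is a function of $C_{\ell+1}$, and $\mathbf W$ is a function of $C_L$.

Given a multiple $\kappa\le K$ of $2L$ and an integer $n\ge1$, consider the following experiment. Each choice is uniform given the preceding ones.

1. Choose a subsystem $(T,e)$ of size $\kappa$.
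2. Choose $J\subseteq T$ of size $\kappa/(2L)$, and let $P=T\setminus J$.
3. Choose demands for the users in $P$. Let $S$ be the tuple of files that they request.
4. Independently choose $n+1$ assignments of demands to the users in $J$.

This produces demand vectors $d^0,\ldots,d^n$ that agree outside $J$. Write $X^i=X_{d^i}$. The vectors are exchangeable. Given $(T,e)$, each of them is uniform on $T$ and independent of $J$.

Suppose that a chain has been assigned to each subsystem of size $\kappa$, and use the chain of the subsystem chosen in step 1. For $0\le\ell\le L-1$, define

$$
h_\ell=\frac1N\,\mathsf E\,I(\mathbf W;C_{\ell+1}|C_\ell),\qquad
m_\ell=\frac1N\,\mathsf E\,\frac1\kappa\sum_{k\in T}I(Z_k;C_{\ell+1}|C_\ell).
$$

These are the normalized size of layer $\ell$ and the memory spent on it. By the chain rule,

$$
\sum_{\ell=0}^{L-1}h_\ell=1,\qquad\sum_{\ell=0}^{L-1}m_\ell\le\frac MN.\tag{5}
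$$

**Theorem 2.** *Let $L\ge2$, $\bar R\ge1$, and $\epsilon\in(0,1)$. There is an integer $K_0$ such that, for every $n\ge1$, there is an integer $N_0$ with the following property. For every caching code with $K\ge K_0$, $N\ge N_0$, and $R\le\bar R$, one can choose a multiple $\kappa\le K_0$ of $2L$ and a chain for each subsystem of size $\kappa$ so that the following hold.*

*(a) For $0\le\ell\le L-1$,*

$$
\lambda_{\ell+1}h_\ell-\epsilon\le m_\ell\le\lambda_\ell h_\ell+\epsilon.\tag{6}
$$

*(b) For each of these subsystems, each $1\le\ell\le L-1$, and each random variable $U$ jointly distributed with its chain,*

$$
\frac1\kappa\sum_{k\in T}I(Z_k;U|C_\ell)\le\Bigl(\lambda_\ell+\frac1{2L}\Bigr)I(C_L;U|C_\ell)+1.\tag{7}
$$

*(c) For $1\le\ell\le L-1$,*

$$
\mathsf E\,I(X^0;S,X^1,\ldots,X^n|C_\ell)\le\epsilon.\tag{8}
$$

We obtain all three properties by nearly minimizing one potential.

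### A. Choice of the Chains

Set

$$
\theta=\frac1{4L},\qquad\eta=\frac{\epsilon\theta^L}{2\bar R},\qquad Q=\Bigl\lceil\frac6{\eta\epsilon}\Bigr\rceil,
$$

and

$$
K_0=(2L)^Q,\qquad N_0=\Bigl\lceil\frac{2(1+K_0+n\bar R)}{\eta\epsilon}\Bigr\rceil.
$$

For a subsystem $\sigma=(T,e)$ and a random variable $C$, let

$$
f_\ell(\sigma,C)=\frac1N\Bigl(\frac1{|T|}\sum_{k\in T}H(Z_k|C)-\lambda_\ell H(\mathbf W|C)\Bigr).
$$

Let $g(\sigma,C)$ be the average of $H(X_d|C)$ over all $d$ that extend $e$. The *potential* of a chain is

$$
\Phi(\sigma;C_0,\ldots,C_L)=\sum_{\ell=1}^{L-1}\bigl(\theta^\ell f_\ell(\sigma,C_\ell)+\eta\,g(\sigma,C_\ell)\bigr).\tag{9}
$$

Let $\Phi^*(\sigma)$ be its infimum over all chains. To every subsystem, assign a chain whose potential is at most $\Phi^*(\sigma)+\theta^L/N$.

Let $\varphi(\kappa)$ be the average of $\Phi^*(\sigma)$ over subsystems of size $\kappa$. We have $|f_\ell|\le1$, $\sum_{\ell\ge1}\theta^\ell\le1$, and $\eta L\bar R\le1$. It follows that

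$$
-1\le\varphi(\kappa)\le2.\tag{10}
$$

### B. Proof of (a) and (b)

These two properties hold for every $\kappa$. Fix $1\le\ell\le L-1$. No modification of an assigned chain can lower its potential by more than $\theta^L/N$.

First replace $C_\ell$ by $C_{\ell+1}$. The average of $f_\ell$ changes by $\lambda_\ell h_\ell-m_\ell$, and $g$ does not increase. Hence $m_\ell\le\lambda_\ell h_\ell+1/N$.

Next replace $C_\ell$ by $C_{\ell-1}$. The average of $f_\ell$ changes by $m_{\ell-1}-\lambda_\ell h_{\ell-1}$, and the average of $g$ increases by at most $\bar R$. Hence

$$
m_{\ell-1}\ge\lambda_\ell h_{\ell-1}-\frac{\eta\bar R}{\theta^\ell}-\frac1N\ge\lambda_\ell h_{\ell-1}-\epsilon,
$$

where we used $N\ge2/\epsilon$. The remaining cases of (6) follow from $m_0\le h_0$ and $m_{L-1}\ge0$. This proves (a).

For (b), replace $C_j$ by $(C_j,U)$ for all $j\ge\ell$, and put $\Delta=I(C_L;U|C_\ell)$. Then $I(\mathbf W;U|C_j)\le\Delta$ for all $j\ge\ell$. Thus $f_\ell$ changes by at most

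$$
\frac1N\Bigl(\lambda_\ell\Delta-\frac1\kappa\sum_{k\in T}I(Z_k;U|C_\ell)\Bigr).
$$

Each later $f_j$ increases by at most $\Delta/N$, and no term $g$ increases. Since $\sum_{j>\ell}\theta^j\le\theta^\ell/(2L)$, near-optimality of the chain gives (7).

### C. Proof of (c)

Let $D(\kappa)$ be the sum of the left side of (8) over $1\le\ell\le L-1$. The following lemma shows that dependence among the broadcasts lowers the potential of smaller subsystems. It is proved in Appendix A.

**Lemma 1.** *For every multiple $\kappa\le K_0$ of $2L$,*

$$
\varphi\Bigl(\frac\kappa{2L}\Bigr)\le\varphi(\kappa)+\frac{1+K_0+n\bar R}{N}-\eta D(\kappa).
$$

Add these inequalities for $\kappa=(2L)^i$, $i\in[Q]$. By (10) and the choice of $N_0$,

$$
\frac1Q\sum_{i=1}^QD\bigl((2L)^i\bigr)\le\frac3{\eta Q}+\frac\epsilon2\le\epsilon.
$$

At least one of these values of $\kappa$ therefore satisfies (8). This proves Theorem 2. ∎

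## V. Proof of Theorem 1

### A. Proof of Achievability

We recall the scheme of [1]. The case $\mu=1$ is trivial, so let $\mu<1$ and $t=\lfloor K\mu\rfloor$. Divide each file into equal binary strings $W_{j,I}$ indexed by the $t$-subsets $I$ of $[K]$. User $k$ stores those with $k\in I$, which takes memory $Nt/K\le\mu N$.

For every $(t+1)$-subset $I$, the server sends

$$
\bigoplus_{k\in I}W_{d_k,I\setminus\{k\}}.
$$

A user $k\in I$ knows all the terms except its own, and so recovers every missing part of its file. The code is linear and hence cancellative. Its rate is

$$
\frac{K-t}{t+1}\le\frac{1-\mu}{\mu}+\frac1{K\mu},
$$

which gives the upper bound in (3).

### B. Proof of the Converse

It suffices to prove (4), and we may assume that $R\le\bar R:=1/\mu$. Fix $L\ge2$ and $\epsilon\in(0,1)$, to be chosen at the end. Take $K_0$ from Theorem 2 and set

$$
n=\Bigl\lceil\frac{K_0+2}{\epsilon}\Bigr\rceil,\qquad\delta_0=\frac{\epsilon}{(n+2)K_0}.\tag{11}
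$$

Take $N_0$ for this $n$, and let $n_0=\max(K_0,N_0)$. Consider a code with $N,K\ge n_0$, $M\le\mu N$, and residual $\delta\le\delta_0$. Let $\kappa$ and the chains be given by Theorem 2.

For $1\le\ell\le L-1$, define

$$
\rho_\ell=\mathsf E\,I(X^0;C_{\ell+1}|C_\ell,S),\qquad
a_\ell=\mathsf E\,\frac1{|P|}\sum_{k\in P}I(A_{k,d^0};C_{\ell+1}|C_\ell,S).
$$

These are the shares of the broadcast and of a typical digest in layer $\ell$. By the chain rule, $\sum_\ell\rho_\ell\le R$.

Put $s_\ell=\lambda_\ell+1/L$ for $0\le\ell\le L-1$. We will show that, for $1\le\ell\le L-1$,

$$
a_\ell\le s_\ell\rho_\ell+3\epsilon\tag{12a}
$$

and

$$
\sum_{j=\ell}^{L-1}a_j\ge\sum_{j=\ell}^{L-1}(h_j-m_j)-2\epsilon.\tag{12b}
$$

We need two lemmas, which are proved in Appendices B and C. Write $B^{<i}=(B^1,\ldots,B^{i-1})$.

**Lemma 2.** *Let $C,C',B^1,\ldots,B^n$ be functions of a random variable $\Omega$. There is a random variable $V$ such that*

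$$
I(\Omega;V|C)\le\sum_{i=1}^nI(B^i;C'|C)\tag{13}
$$

*and, for every function $Y$ of $\Omega$ and all functions $A^i$ of $B^i$,*

$$
I(Y;V|C)\ge\sum_{i=1}^n\Bigl(I(A^i;C'|C)-H(A^i|Y,C)-I(B^i;B^{<i}|C)\Bigr).\tag{14}
$$

**Lemma 3.** *For every $(k,d)$, every random variable $C$, and every tuple $S$ of files that includes $W_{d_k}$,*

$$
H(A_{k,d}|C,S)\ge H(W_{d_k}|Z_k,C)-I(X_d;S|C)-\delta_{k,d}.
$$

*Proof of (12a).* Fix an outcome of the experiment in Section IV. For $i\in[n]$, let

$$
B^i=\bigl(X^i,(A_{k,d^i})_{k\in P}\bigr),\qquad\tau_i=\sum_{k\in P}\delta_{k,d^i}.
$$

If $k$ is uniform on $P$, then $(k,d^i)$ is uniform on $[K]\times[N]^K$ under the experiment. Hence $\mathsf E\,\tau_i\le K_0\delta$.

For $k\in P$, the file requested by user $k$ is part of $S$. Whichever of (2a) and (2b) defines the digest, we therefore have

$$
H(B^i|X^i,S)\le\tau_i,\qquad H(A_{k,d^i}|Z_k,S)\le\tau_i\quad(k\in P).\tag{15}
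$$

Apply Lemma 2 with $\Omega=C_L$, $C=(C_\ell,S)$, and $C'=C_{\ell+1}$, and let $U=(S,V)$. Since $H(S)\le K_0$, (13) and (15) give

$$
\mathsf E\,I(C_L;U|C_\ell)\le K_0+n(\rho_\ell+K_0\delta).\tag{16}
$$

By (15), with $X^{<i}=(X^1,\ldots,X^{i-1})$,

$$
I(B^i;B^{<i}|C_\ell,S)\le I(X^i;S,X^{<i}|C_\ell)+\sum_{j\le i}\tau_j.
$$

By (8) and exchangeability, the average of the right side is at most $\epsilon+nK_0\delta$.

For $k\in P$, we have $I(Z_k;U|C_\ell)\ge I(Z_k;V|C_\ell,S)$. Bound the latter by (14) with $Y=Z_k$ and $A^i=A_{k,d^i}$. For $k\in J$, use $I(Z_k;U|C_\ell)\ge0$. Since $|P|/\kappa=1-1/(2L)$, we obtain

$$
\mathsf E\,\frac1\kappa\sum_{k\in T}I(Z_k;U|C_\ell)\ge\Bigl(1-\frac1{2L}\Bigr)\,n\,\bigl(a_\ell-\epsilon-(n+1)K_0\delta\bigr).\tag{17}
$$

Inequality (7) applies to $U$ for every outcome of the experiment. Average it and substitute (16) and (17). For $\ell\ge1$,

$$
\frac{\lambda_\ell+1/(2L)}{1-1/(2L)}\le s_\ell\le1.
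$$

Dividing by $n(1-1/(2L))$ thus yields

$$
a_\ell\le s_\ell\rho_\ell+\epsilon+(n+2)K_0\delta+\frac{K_0+2}{n}.
$$

Together with (11), this gives (12a).

*Proof of (12b).* The digests are functions of $C_L$, so

$$
\sum_{j=\ell}^{L-1}a_j=\mathsf E\,\frac1{|P|}\sum_{k\in P}H(A_{k,d^0}|C_\ell,S).
$$

The chain depends only on $(T,e)$. Given $(T,e)$, the vector $d^0$ is uniform on $T$ and independent of $P$. Hence Lemma 3, (8), and $\delta\le\epsilon$ give

$$
\sum_{j=\ell}^{L-1}a_j\ge\mathsf E\,\frac1\kappa\sum_{k\in T}\frac1N\sum_{i=1}^NH(W_i|Z_k,C_\ell)-2\epsilon.
$$

Since $Z_k$ is a function of the library,

$$
\sum_{i=1}^NH(W_i|Z_k,C_\ell)\ge H(\mathbf W|Z_k,C_\ell)=H(\mathbf W|C_\ell)-H(Z_k|C_\ell).
$$

After averaging and dividing by $N$, the last expression equals $\sum_{j\ge\ell}(h_j-m_j)$. This proves (12b).

*Combining the layers.* The weights $1/s_\ell$ increase with $\ell$ and are at most $L/2$. Multiply (12b) by $1/s_1$ for $\ell=1$ and by $1/s_\ell-1/s_{\ell-1}$ for $\ell\ge2$. Adding the results gives

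$$
\sum_{\ell=1}^{L-1}\frac{a_\ell}{s_\ell}\ge\sum_{\ell=1}^{L-1}\frac{h_\ell-m_\ell}{s_\ell}-L\epsilon.
$$

By (12a), and by the bound $m_\ell\le s_\ell h_\ell+\epsilon$ from (6),

$$
R\ge\sum_{\ell=1}^{L-1}\rho_\ell\ge\sum_{\ell=1}^{L-1}h_\ell\Bigl(\frac1{s_\ell}-1\Bigr)-3L^2\epsilon.
$$

Since $s_0>1$, including the term $\ell=0$ can only decrease the last sum. Thus, by (5),

$$
R\ge\sum_{\ell=0}^{L-1}\frac{h_\ell}{s_\ell}-1-3L^2\epsilon.\tag{18}
$$

On the other hand, $s_\ell=\lambda_{\ell+1}+2/L$, so (5) and (6) give

$$
\sum_{\ell=0}^{L-1}s_\ell h_\ell\le\mu+\frac2L+L\epsilon.
$$

By the Cauchy–Schwarz inequality, $\bigl(\sum_\ell h_\ell/s_\ell\bigr)\bigl(\sum_\ell s_\ell h_\ell\bigr)\ge1$. Hence (18) implies

$$
R\ge\frac1{\mu+2/L+L\epsilon}-1-3L^2\epsilon.
$$

Choosing first $L$ large and then $\epsilon$ small, in terms of $\mu$ and $\gamma$ only, proves (4) and hence Theorem 1. ∎

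## VI. Concluding Remarks

When users decode by cancelling interference, neither coding across files nor nonlinear encoding lowers the limiting rate of coded caching. The layers of Theorem 2 exist for every code. The restriction on the decoders enters only through (15) and Lemma 3, where the digests link the broadcast to the caches.

The following questions remain.

- Does (4) hold without a bound on the residual? Our argument gives no improvement for codes whose residual is large.
- For fixed $K$ and integer $K\mu$, is (1) the limiting optimal rate of cancellative codes as $N\to\infty$? The proof passes to smaller sets of users and so requires $K$ to be large.
- How large must the system be? The value of $n_0$ obtained here is doubly exponential in a polynomial in $1/\gamma$ and $1/\mu$.

## Appendix A: Proof of Lemma 1

Fix an outcome of the experiment, except for the assignment to $J$ that defines $d^0$. Let $C_0,\ldots,C_L$ be the chain of $\sigma=(T,e)$. Let $\sigma'=(J,e')$, where $e'$ extends $e$ by the demands chosen for $P$. Under the experiment, $\sigma'$ is a uniform subsystem of size $\kappa/(2L)$.

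Put $G=(S,X^1,\ldots,X^n)$. Then $\mathsf E\,H(G)\le K_0+n\bar R$. The sequence $C_0,(C_1,G),\ldots,(C_L,G)$ is a chain, so its potential for $\sigma'$ is at least $\Phi^*(\sigma')$.

Conditioning on $G$ does not increase the entropy of a cache, and it reduces the entropy of the library by at most $H(G)$. Hence

$$
f_\ell\bigl(\sigma',(C_\ell,G)\bigr)\le f_\ell(\sigma',C_\ell)+\frac{H(G)}N.
$$

Since $J$ is a uniform subset of $T$ and the chain does not depend on $J$,

$$
\mathsf E\,f_\ell(\sigma',C_\ell)=\mathsf E\,f_\ell(\sigma,C_\ell).
$$

The vector $d^0$ is a uniform extension of $e'$, independent of $d^1,\ldots,d^n$ given the first three steps. Therefore

$$
\mathsf E\,g\bigl(\sigma',(C_\ell,G)\bigr)=\mathsf E\,H(X^0|C_\ell,G)=\mathsf E\,g(\sigma,C_\ell)-\mathsf E\,I(X^0;G|C_\ell).
$$

Substituting these relations into (9) and using $\sum_{\ell\ge1}\theta^\ell\le1$ gives

$$
\varphi\Bigl(\frac\kappa{2L}\Bigr)\le\mathsf E\,\Phi(\sigma;C_0,\ldots,C_L)+\frac{K_0+n\bar R}N-\eta D(\kappa).
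$$

The first term on the right is at most $\varphi(\kappa)+1/N$, which proves the lemma. ∎

## Appendix B: Proof of Lemma 2

Given $\Omega$, draw $V^1,\ldots,V^n$ independently, with $V^i$ drawn from the conditional distribution of $C'$ given $(B^i,C)$. Let $V=(V^1,\ldots,V^n)$. The triple $(V^i,B^i,C)$ has the same distribution as $(C',B^i,C)$. Hence

$$
I(\Omega;V|C)=H(V|C)-\sum_iH(V^i|B^i,C)\le\sum_iI(B^i;V^i|C)=\sum_iI(B^i;C'|C),
$$

which is (13).

For (14), the chain rule gives

$$
\begin{aligned}
I(Y;V|C)&=\sum_i\bigl(I(Y,V^{<i};V^i|C)-I(V^{<i};V^i|C)\bigr)\\
&\ge\sum_i\bigl(I(Y;V^i|C)-I(V^{<i};V^i|C)\bigr).
\end{aligned}
$$

Given $C$, the variables $V^i\to B^i\to B^{<i}\to V^{<i}$ form a Markov chain. Thus $I(V^{<i};V^i|C)\le I(B^i;B^{<i}|C)$.

Finally, $A^i$ is a function of $B^i$, so $(V^i,A^i,C)$ has the same distribution as $(C',A^i,C)$. It follows that

$$
I(Y;V^i|C)\ge I(A^i;V^i|C)-H(A^i|Y,C)=I(A^i;C'|C)-H(A^i|Y,C).
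$$

Combining these bounds proves (14). ∎

## Appendix C: Proof of Lemma 3

Write $A=A_{k,d}$, $X=X_d$, $Z=Z_k$, and $W=W_{d_k}$. We have

$$
H(A|C,S)\ge I(A;X|C,S)=I(A,S;X|C)-I(X;S|C).
$$

It remains to show that $I(A,S;X|C)\ge H(W|Z,C)-\delta_{k,d}$.

If $\delta_{k,d}$ is attained in (2a), then

$$
\begin{aligned}
I(A,S;X|C)&\ge H(A|C)-H(A|X)\\
&\ge I(A;W|Z,C)-H(A|X)\\
&\ge H(W|Z,C)-H(W|A,Z)-H(A|X).
\end{aligned}
$$

If it is attained in (2b), then, since $S$ includes $W$,

$$
\begin{aligned}
I(A,S;X|C)&\ge I(W;X|A,C)\\
&\ge H(W|A,Z,C)-H(W|A,X)\\
&\ge H(W|Z,C)-H(A|Z)-H(W|A,X).
\end{aligned}
$$

In each case the two subtracted terms add up to at most $\delta_{k,d}$. ∎
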